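\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Si}{{\mathbb S}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The Best Constant in the Chang--Marshall Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the mean of $e^{|f|^2}$ over the unit circle is at most $e$ whenever $f$ is analytic in the disc, vanishes at the origin and has normalized Dirichlet integral at most one. Equality holds only for rotations. This settles a conjecture made by Andreev and Matheson in 1994. The bound remains true with the area of the range in place of the Dirichlet integral, it improves sharply under rotational symmetry, and it extends to minimal discs. The proof rests on a weighted isoperimetric inequality which, at the critical exponent, has an explicit extremal for every position of the center of mass, as does an inequality of Chang and Gui.
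\end{abstract}

\section{Introduction}

Let $D$ be the unit disc and let $d\omega=d\theta/2\pi$ on $\Si^1=\partial D$. For $f=\sum_{n\ge1}a_nz^n$ analytic in $D$ define
\begin{equation}\label{functional}
\calD(f)=\frac1\pi\int_D|f'|^2dA=\sum_{n\ge1}n|a_n|^2,\qquad
\Lambda_\alpha(f)=\int_{\Si^1}e^{\alpha|f|^2}d\omega ,
\end{equation}
and set
\[
\calB:=\{f \hbox{ analytic in } D:\ f(0)=0,\ \calD(f)\le1\}.
\]
An estimate of Beurling shows that $\Lambda_\alpha$ is bounded on $\calB$ for $\alpha<1$, while it is unbounded for $\alpha>1$. Answering a question of Moser, Chang and Marshall \cite{CM} proved boundedness at $\alpha=1$. Marshall \cite{Ma} later found a shorter proof, and Ess\'en \cite{Es} extended the result to harmonic majorants of $e^{|w|^2}$ on plane domains of area $\pi$.

None of these arguments gives the best constant. Andreev and Matheson \cite{AM} showed that extremals exist for $\alpha<1$ and that $f(z)=z$ is a local maximum in a suitable sense. They proposed the following.

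\medskip
\noindent{\bf Conjecture A.} For $0<\alpha\le1$,
\[
\sup_{f\in\calB}\Lambda_\alpha(f)=\Lambda_\alpha(z)=e^\alpha .
\]

Cima and Matheson \cite{CiM} studied the weak continuity of $\Lambda_1$, and Matheson and Pruss \cite{MP} studied existence and regularity of extremals for functionals of this type. For powers instead of the exponential, the model result is the inequality of Alexander, Taylor and Ullman \cite{ATU},
\begin{equation}\label{ATU}
\int_{\Si^1}|f|^2d\omega\le\frac{|f(D)|}{\pi},\qquad f(0)=0,
\end{equation}
where $|f(D)|$ is the area of the range, counted without multiplicity. Sakai \cite{Sa} treated other powers and higher dimensions.

To our knowledge Conjecture A has remained open. We prove it below, in a stronger form which also implies \eqref{ATU}.

\section{A Sharp Chang--Marshall Type Inequality}

To explain our approach, we begin with the Lebedev--Milin inequality: for $v$ real and harmonic in $D$,
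\begin{equation}\label{LM}
\log\int_{\Si^1}e^vd\omega\le v(0)+\frac1{4\pi}\int_D|\nabla v|^2dA .
\end{equation}
Taking $v=2\sqrt\alpha\,\re(\bar\xi f)$ and integrating against $\pi^{-1}e^{-|\xi|^2}dA(\xi)$ gives $\Lambda_\alpha\le(1-\alpha)^{-1}$ on $\calB$. This bound says nothing at $\alpha=1$. The critical case is also delicate near $f=z$. The second variation of $\Lambda_1$ vanishes in the direction which moves the center of mass of $e^{|f|^2}d\omega$, and along a suitable curve the functional is flat up to sixth order (Section 4).

A degeneracy of the same kind appears in the work of Chang and Gui \cite{CG} on $\Si^2$. With $d\sigma$ the normalized area, they proved that
\begin{equation}\label{CG}
\frac12\log\Big[\Big(\int e^{2u}d\sigma\Big)^2-\Big|\int e^{2u}x\,d\sigma\Big|^2\Big]
\le\frac23\int|\nabla u|^2d\sigma+2\int u\,d\sigma .
\end{equation}
(See also \cite{Be} for a family of determinant inequalities containing \eqref{CG}, and \cite{GK} for its stability.) Aubin-type inequalities such as those of \cite{GM,GLWY} require the center of mass to vanish. The idea of \cite{CG} is to let it move instead. One looks for an inequality in which, at one critical value of the parameter, every position of the center carries an explicit extremal. For \eqref{CG} these extremals are $u=-\frac32\log(1-\vec a\cdot x)$, $|\vec a|<1$.

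The functional $\Lambda_1$ has no such family of extremals. However, its derivative along the level lines of the Green function is controlled by an inequality which does have one, and this is enough.

Let $m\ge1$ be an integer. We call a plane set {\em $m$-symmetric} if it is invariant under multiplication by $e^{2\pi i/m}$, and we put
\[
\calB_m:=\{f\in\calB:\ f(e^{2\pi i/m}z)=e^{2\pi i/m}f(z)\}.
\]
For $m=1$ these conditions are empty, and $\calB_1=\calB$. Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega$ be an $m$-symmetric plane domain of finite area with $0\in\Omega$.

i) The function $\exp(m\pi|w|^2/|\Omega|)$ has a harmonic majorant in $\Omega$, and the least one satisfies
\begin{equation}\label{domain}
H(0)\le e^m .
\end{equation}
If equality holds, then $\Omega$ is a disc centered at $0$ with a polar set removed.

ii) If $f$ is analytic in $D$, $f(0)=0$ and $f(D)=\Omega$, then
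\begin{equation}\label{range}
\int_{\Si^1}\exp\Big(\frac{m\pi|f|^2}{|f(D)|}\Big)d\omega\le e^m ,
\end{equation}
with equality if and only if $f$ is a constant multiple of an inner function.

iii) For $0<\alpha\le m$ we have
\begin{equation}\label{dirichlet}
\Lambda_\alpha(f)\le e^\alpha,\qquad\forall f\in\calB_m ,
\end{equation}
with equality if and only if $f(z)=e^{i\gamma}z$, $\gamma\in\R$. For $\alpha>m$, $\sup_{\calB_m}\Lambda_\alpha=\infty$.

In particular, Conjecture A is true.
\end{theorem}

In probabilistic terms, i) with $m=1$ says that planar Brownian motion started at $0$ and stopped on leaving $\Omega$ satisfies ${\mathbb E}\exp(\pi|B_\tau|^2/|\Omega|)\le e$.

We prove the inequalities in this section and treat the equality cases in Section 3. The strategy is to attach to a closed curve $w$ the new curve
\[
\zeta=\exp\Big(\frac{|w|^2}2+i\int\im(\bar w\,dw)\Big),\qquad d\zeta=\zeta\,\bar w\,dw .
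\]
The argument of $\zeta$ increases by twice the area enclosed by $w$. Hence $\zeta$ closes up after one turn exactly when that area is $\pi$, which is the critical normalization. The length and area of $\zeta$ do not depend on the position of its center of mass, so the isoperimetric inequality for $\zeta$ leaves that center free.

We then differentiate along the level lines of the Green function and apply the Cauchy--Schwarz inequality. This last scheme is classical \cite{PS}. The new ingredient is the curve $\zeta$.

The first step is Hurwitz's Fourier proof of the isoperimetric inequality, adapted to a cone of angle at least $2\pi$. On such a cone the inequality is a form of Weil's inequality for nonpositive curvature.

\begin{proposition}\label{curve}
Let $\rho>0$ and $\chi$ be real $C^1$ functions on $[0,T]$ with
\[
\rho(T)=\rho(0),\qquad \chi(T)-\chi(0)=2\pi\vartheta,\quad\vartheta\ge1 .
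\]
Put $\zeta=\rho e^{i\chi}$ and $L=\int_0^T|\zeta'|dt$. Then
\begin{equation}\label{iso}
2\pi\int_0^T\rho^2\chi'\,dt\le L^2 .
\end{equation}
If $\zeta'$ does not vanish, equality holds if and only if $\vartheta=1$ and $\zeta$ describes once a circle surrounding the origin.
\end{proposition}

\noindent{\bf Proof}:
Both sides are independent of the parametrization. Take any $C^1$ parameter $\tau\in[0,2\pi]$, write $d\omega=d\tau/2\pi$, and set
\[
\lambda=(\vartheta-1)\Big/\int\rho^{-2}d\omega\ \ge0,\qquad
\tilde\chi(\tau)=\chi(\tau)-\lambda\int_0^\tau\rho^{-2}.
\]
Then $\tilde\chi$ increases by $2\pi$, so $\tilde\zeta=\rho e^{i\tilde\chi}$ is a closed curve. Write $\tilde\zeta=\sum c_ne^{in\tau}$. We have
\[
\sum n^2|c_n|^2=\int|\tilde\zeta'|^2d\omega=\int|\zeta'|^2d\omega-2\lambda\vartheta+\lambda(\vartheta-1),
\]
\[
\sum n|c_n|^2=\int\rho^2\tilde\chi'd\omega=\int\rho^2\chi'd\omega-\lambda .
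\]
Subtracting,
\begin{equation}\label{hurwitz}
\int|\zeta'|^2d\omega-\int\rho^2\chi'd\omega=\lambda\vartheta+\sum_{n\in\mathbb Z}n(n-1)|c_n|^2\ \ge0 .
\end{equation}
Note that the center of mass $c_0$ does not appear on the right.

Now choose $d\tau$ proportional to $(|d\zeta/dt|+\epsilon)dt$. Then $|d\zeta/d\tau|\le(L+\epsilon T)/2\pi$, and \eqref{iso} follows from \eqref{hurwitz} as $\epsilon\to0$.

If $\zeta'$ does not vanish we may take $\epsilon=0$. Equality then means that $\lambda=0$ and $\zeta=c_0+c_1e^{i\tau}$. Since the winding number about the origin is one, $|c_0|<|c_1|$. $\blacksquare$

\begin{proposition}\label{weighted}
Let $U$ be a bounded $m$-symmetric domain with smooth boundary, $0\in U$ and $|U|\ge m\pi$. Then
\begin{equation}\label{wiso}
4\pi m\int_U(1+|w|^2)e^{|w|^2}dA\le\Big(\int_{\partial U}|w|e^{|w|^2/2}ds\Big)^2 .
\end{equation}
\end{proposition}

\noindent{\bf Proof}:
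Filling the holes of $U$ preserves the hypotheses, increases the left side and decreases the right side. So we may assume that $\partial U$ is a single Jordan curve $w(t)$, $0\le t\le\ell$, positively oriented and parametrized by arc length.

The $m$ rotations act freely on this curve as shifts of $t$, hence as the shifts by multiples of $\ell/m$. Therefore $|w|$ and $\im(\bar ww')$ have period $T=\ell/m$. On $[0,T]$ put
\begin{equation}\label{lift}
\rho=e^{|w|^2/2},\qquad\chi(t)=\int_0^t\im(\bar ww'),\qquad\zeta=\rho e^{i\chi}.
\end{equation}
Then $\rho(T)=\rho(0)$ and $\chi(T)=2|U|/m\ge2\pi$. Since $\zeta'=\bar ww'\zeta$,
\[
m\int_0^T|\zeta'|dt=\int_{\partial U}|w|e^{|w|^2/2}ds .
\]
With $w=x+iy$, Green's theorem gives
\[
m\int_0^T\rho^2\chi'dt=\int_{\partial U}e^{|w|^2}(x\,dy-y\,dx)=2\int_U(1+|w|^2)e^{|w|^2}dA .
\]
Substituting these two formulas into \eqref{iso} gives \eqref{wiso}. $\blacksquare$

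\medskip

Next let $\Omega$ be a bounded $m$-symmetric domain with smooth boundary and $0\in\Omega$. Let $G=-\log|w|+h(w)$ be its Green function with pole at $0$. For $t\ge0$ put
\[
\Omega_t=\{G>t\},\qquad\kappa(t)=\frac{m\pi}{|\Omega_t|}.
\]
Each $\Omega_t$ is $m$-symmetric, and it is connected by the maximum principle. Define
\begin{equation}\label{Psi}
\Psi(t,\kappa)=1+\frac1{2\pi}\int_\Omega(G-t)_+\,\Delta e^{\kappa|w|^2}dA,\qquad
\Phi(t)=\Psi(t,\kappa(t)).
\end{equation}
If $t$ is a regular value of $G$, Green's formula gives
\begin{equation}\label{harm}
\Psi(t,\kappa)=\frac1{2\pi}\int_{\partial\Omega_t}e^{\kappa|w|^2}|\nabla G|\,ds .
\end{equation}
This is the integral of $e^{\kappa|w|^2}$ against the harmonic measure of $\Omega_t$ at $0$.

\begin{proposition}\label{levels}
The function $\Phi$ is nondecreasing on $[0,\infty)$, and $\Phi(t)\to e^m$ as $t\to\infty$. If $t$ is a regular value and $\Phi'(t)=0$, then $|w|e^{\kappa(t)|w|^2/2}|\nabla G|$ is constant on $\partial\Omega_t$.
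\end{proposition}

\noindent{\bf Proof}:
By Hopf's lemma $\nabla G\ne0$ on $\partial\Omega$. As $\partial G/\partial w$ is holomorphic in $\Omega\setminus\{0\}$ with a pole at $0$, $G$ has only finitely many critical points. Its level sets have zero area, so $\Psi$ is $C^1$ and $\kappa(t)$ is continuous. Thus $\Phi$ is continuous, and it suffices to show that $\Phi'\ge0$ at regular values.

At a regular value, the coarea formula gives
\[
\kappa'=\frac{\kappa^2}{m\pi}\int_{\partial\Omega_t}\frac{ds}{|\nabla G|}.
\]
We compute $\partial_t\Psi$ from \eqref{Psi}, using $\Delta e^{\kappa|w|^2}=4\kappa(1+\kappa|w|^2)e^{\kappa|w|^2}$, and we compute $\partial_\kappa\Psi$ from \eqref{harm}. The result is
\begin{equation}\label{derivative}
\begin{split}
2\pi^2m\,\Phi'(t)={}&\kappa^2\int_{\partial\Omega_t}\frac{ds}{|\nabla G|}\int_{\partial\Omega_t}|w|^2e^{\kappa|w|^2}|\nabla G|\,ds\\
&-4\pi m\kappa\int_{\Omega_t}(1+\kappa|w|^2)e^{\kappa|w|^2}dA .
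\end{split}
\end{equation}
Apply the Cauchy--Schwarz inequality to the first term, and pass to the domain $U=\sqrt\kappa\,\Omega_t$, which has area $m\pi$. By Proposition \ref{weighted},
\[
2\pi^2m\,\Phi'(t)\ge\Big(\int_{\partial U}|w|e^{|w|^2/2}ds\Big)^2-4\pi m\int_U(1+|w|^2)e^{|w|^2}dA\ge0 .
\]
If $\Phi'(t)=0$, equality holds in the Cauchy--Schwarz inequality, which is the last assertion.

Finally, as $t\to\infty$ we have $|w|=e^{h(0)-t}(1+o(1))$ uniformly on $\partial\Omega_t$. Hence $\kappa(t)|w|^2\to m$ uniformly there, and $\Phi(t)\to e^m$ by \eqref{harm}. $\blacksquare$

\medskip
\noindent{\bf Proof of Theorem \ref{main}, apart from the equality cases}
\medskip

i) Exhaust $\Omega$ by bounded $m$-symmetric domains $\Omega^1\Subset\Omega^2\Subset\cdots$ with smooth boundaries, all containing $0$. One may take components of regular sublevel sets of a smooth symmetric exhaustion function.

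Let $u=\exp(m\pi|w|^2/|\Omega|)$, and let $H_k$ be harmonic in $\Omega^k$ with boundary values $u$. Since $u$ is subharmonic, $u\le H_k\le H_{k+1}$ in $\Omega^k$. Denote by $\Phi_k$ the function \eqref{Psi} of $\Omega^k$. As $|\Omega^k|\le|\Omega|$, formula \eqref{harm} and Proposition \ref{levels} give
\begin{equation}\label{chain}
H_k(0)\le\Phi_k(0)\le\Phi_k(t)\le e^m,\qquad t\ge0 .
\end{equation}
By Harnack's theorem $H=\lim H_k$ is harmonic in $\Omega$. It is the least harmonic majorant of $u$, and \eqref{domain} holds.

ii) The function $H\circ f$ is a harmonic majorant of $u\circ f$. In particular $f$ belongs to the Hardy space $H^2$ and has radial limits almost everywhere. For $r<1$,
\[
\int_{\Si^1}u(f(rz))\,d\omega\le H(f(0))\le e^m ,
\]
and \eqref{range} follows from Fatou's lemma.

iii) If $f\in\calB_m$ is not identically zero, its range is $m$-symmetric and $|f(D)|\le\pi\calD(f)\le\pi$. So \eqref{range} gives $\Lambda_m(f)\le e^m$. For $\alpha\le m$, H\"older's inequality gives $\Lambda_\alpha(f)\le\Lambda_m(f)^{\alpha/m}\le e^\alpha$.

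For $\alpha>m$ we use a symmetric version of Beurling's functions,
\[
g_a(z)=\sum_{n\ge1,\ n\equiv1\ ({\rm mod}\ m)}\frac{a^nz^n}{n},\qquad0<a<1 .
\]
As $a\to1$, both $\calD(g_a)$ and $g_a(1)$ equal $\frac1m\log\frac1{1-a}+O(1)$. For $|\theta|\le1-a$ we have $|g_a(e^{i\theta})-g_a(1)|\le|\theta|\sum_{n\ge1}a^n\le1$. Hence $f_a=g_a/\sqrt{\calD(g_a)}\in\calB_m$ satisfies
\[
\Lambda_\alpha(f_a)\ge c\,(1-a)^{1-\alpha/m}\to\infty\quad\hbox{as }a\to1 ,
\]
where $c>0$ does not depend on $a$. $\blacksquare$

\section{Uniqueness and symmetry}

We first describe the extremals of \eqref{wiso}. As with \eqref{CG}, there is one for each position of the center at the critical value of the parameter, and none beyond it.

\begin{proposition}\label{family}
i) If $|U|>m\pi$, or if $U$ is not simply connected, then \eqref{wiso} is strict.

ii) For each $a\in[0,1)$ there is a domain $U_a$ of area $m\pi$, unique up to rotation, whose curve \eqref{lift} is, up to rotation and reparametrization,
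\begin{equation}\label{circle}
\zeta=c\,(e^{i\tau}+a),\qquad0\le\tau\le2\pi ,
\end{equation}
for some $c>0$. Equality holds in \eqref{wiso} exactly for the rotations of these domains. The domain $U_0$ is the disc $\{|w|^2<m\}$.
\end{proposition}

\noindent{\bf Proof}:
Since $0\notin\partial U$, the derivative $\zeta'$ does not vanish. By the proof of Proposition \ref{weighted} and the equality case of Proposition \ref{curve}, equality holds if and only if $U$ has no holes, $|U|=m\pi$, and $\zeta$ has the form \eqref{circle} up to rotation and reparametrization. This proves i).

It remains to recover the boundary from \eqref{circle}. Write $w=\sqrt q\,e^{i\varphi}$. Then \eqref{lift} reads
\begin{equation}\label{recover}
q=\log\big(c^2|e^{i\tau}+a|^2\big),\qquad
\frac{d\varphi}{d\tau}=\frac1q\frac{d\chi}{d\tau},\qquad
\frac{d\chi}{d\tau}=\re\frac{e^{i\tau}}{e^{i\tau}+a}>0 .
\end{equation}
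We need $q>0$, that is $c>(1-a)^{-1}$. We also need $\varphi$ to increase by $2\pi/m$ over one period:
\[
\int_0^{2\pi}\frac1q\frac{d\chi}{d\tau}\,d\tau=\frac{2\pi}m .
\]
The left side is continuous and strictly decreasing in $c$. It tends to $0$ as $c\to\infty$. It tends to $\infty$ as $c\downarrow(1-a)^{-1}$, because the limiting $q$ vanishes at least to second order at $\tau=\pi$. Hence $c$ is uniquely determined.

For this $c$, \eqref{recover} defines over $m$ periods a smooth star-shaped $m$-symmetric curve. It encloses the area $\frac m2\int_0^{2\pi}\chi'd\tau=m\pi$. $\blacksquare$

\medskip

In \eqref{domain}, by contrast, only the centered configuration is extremal. The reason lies in the Cauchy--Schwarz step.

\begin{proposition}\label{rigid}
If equality holds in \eqref{domain}, then $\Omega=\{|w|<R\}\setminus E$ for some $R>0$ and some polar set $E$.
\end{proposition}

\noindent{\bf Proof}:
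The Green functions $G_k$ of the domains $\Omega^k$ increase to the Green function $G$ of $\Omega$, which exists because the complement of $\Omega$ has positive area. By the maximum principle, $G$ is bounded outside any neighborhood of $0$. So for a large $t_0$ the set $\Omega_{t_0}=\{G>t_0\}$ is a smooth Jordan domain, with Green function $G-t_0$.

For $t\ge t_0$ define $\Phi(t)$ by \eqref{Psi}. By dominated convergence $\Phi_k(t)\to\Phi(t)$. If $H(0)=e^m$, then \eqref{chain} shows that $\Phi(t)=e^m$ for all $t\ge t_0$.

Let $g:D\to\Omega_{t_0}$ be a conformal map with $g(0)=0$. By symmetry,
\[
g(z)=cz\sum_{k\ge0}b_kz^{km},\qquad b_0=1 .
\]
The level lines of $G$ are the images of the circles $|z|=r$, and $|\nabla G|=1/|zg'|$. Put
\[
A(r)=\frac{|g(rD)|}\pi=|c|^2r^2\sum_{j\ge0}(jm+1)|b_j|^2r^{2jm}.
\]
By the last assertion of Proposition \ref{levels}, the function
\[
\log\Big|\frac{zg'}{g}\Big|^2-\frac{m|g|^2}{A(r)}
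\]
is constant on each circle $|z|=r$. Write $\log(zg'/g)=\sum_{k\ge1}l_kz^{km}$. Comparing the coefficients of $e^{ikm\theta}$, we find for all $k\ge1$ and $0<r<1$
\begin{equation}\label{coeff}
l_k\sum_{j\ge0}(jm+1)|b_j|^2r^{2jm}=m\sum_{j\ge0}b_{j+k}\bar b_j\,r^{2jm}.
\end{equation}

The constant terms give $l_k=mb_k$ for all $k$. A direct expansion gives
\[
l_2=2mb_2-mb_1^2-\frac{m^2}2b_1^2,\qquad\hbox{hence}\quad b_2=\Big(1+\frac m2\Big)b_1^2 .
\]
The coefficient of $r^{2m}$ in \eqref{coeff} with $k=1$ gives $(m+1)|b_1|^2b_1=b_2\bar b_1$. Together these two relations force $b_1=0$. If $b_k$, $k\ge2$, were the first nonzero coefficient after $b_0$, we would have $l_k=kmb_k\ne mb_k$. Therefore $g(z)=cz$.

Thus $G=\log(R/|w|)$ near $0$ for some $R>0$, and then in all of $\Omega$ by analyticity. Since $G>0$, we have $\Omega\subset\{|w|<R\}$. At a point of $\partial\Omega$ with $|w|<R$ the function $G$ does not tend to $0$, so the point is irregular. By Kellogg's theorem such points form a polar set $E$. A relatively closed polar set does not disconnect the disc, so $\Omega=\{|w|<R\}\setminus E$. $\blacksquare$

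\medskip
\noindent{\bf Proof of the equality cases in Theorem \ref{main}}
\medskip

Part i) is Proposition \ref{rigid}.

Equality in \eqref{range} implies $H(0)=e^m$. Then $|f|<R$ and $|\Omega|=\pi R^2$, so equality forces $|f|=R$ almost everywhere on $\Si^1$. Conversely, if $f/R$ is inner, then $|f(D)|\le\pi R^2$, and the left side of \eqref{range} is at least $e^m$.

Equality in \eqref{dirichlet} implies $\Lambda_m(f)=e^m$. Hence $|f(D)|=\pi$ and equality holds in \eqref{range}, so $f$ is inner. Then $\sum|a_n|^2=1\ge\sum n|a_n|^2$, which gives $f(z)=e^{i\gamma}z$. The converse is clear. $\blacksquare$

\section{Second Variation of $\Lambda_\alpha$}

We now examine $\Lambda_\alpha$ near the maximizer. This shows the role of the center of mass and the limits on any stability estimate.

Let $p=\sum_{n\ge2}b_nz^n$ be a polynomial and put $f_\epsilon=(z+\epsilon p)/\sqrt{\calD(z+\epsilon p)}$. On $\Si^1$,
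\[
|f_\epsilon|^2=1+2\epsilon\re(\bar zp)+\epsilon^2\Big(|p|^2-\sum n|b_n|^2\Big)+O(\epsilon^3).
\]
Therefore
\begin{equation}\label{second}
\Lambda_\alpha(f_\epsilon)=e^\alpha\Big(1+\alpha\epsilon^2\sum_{n\ge2}(\alpha+1-n)|b_n|^2+O(\epsilon^3)\Big),
\end{equation}
while the center of mass is
\[
\frac1{\Lambda_\alpha(f_\epsilon)}\int_{\Si^1}e^{\alpha|f_\epsilon|^2}z\,d\omega=\alpha\epsilon\,\bar b_2+O(\epsilon^2).
\]

\begin{proposition}\label{variation}
i) The quadratic form in \eqref{second} is negative definite for $0<\alpha<1$ and indefinite for $\alpha>1$. For $\alpha=1$ its kernel is spanned by $z^2$, the only mode which moves the center of mass to first order.

ii) For real $b$ let $g=z+bz^2+\frac32b^2z^3+\frac{31}{12}b^3z^4$ and $f=g/\sqrt{\calD(g)}$. Then
\begin{equation}\label{sixth}
\Lambda_1(f)=e\Big(1-\frac{b^6}{24}+O(b^8)\Big).
\end{equation}
Consequently no estimate $e-\Lambda_1(f)\ge c\inf_\gamma\calD(f-e^{i\gamma}z)^{\nu/2}$ with $c>0$ and $\nu<6$ can hold on $\calB$.
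\end{proposition}

\noindent{\bf Proof}:
Part i) follows from \eqref{second}. For ii), put $x=b^2$. On $\Si^1$,
\[
|f|^2=s_0+2\re(s_1z+s_2z^2+s_3z^3),
\]
where
\[
s_0=1-x-\tfrac52x^2-\tfrac{397}{48}x^3+O(x^4),\qquad
s_1=b\big(1-\tfrac12x-\tfrac{15}8x^2+O(x^3)\big),
\]
\[
s_2=\tfrac32x-\tfrac5{12}x^2+O(x^3),\qquad s_3=\tfrac{31}{12}b^3+O(b^5).
\]
Parseval's identity for $\exp(s_1z+s_2z^2+s_3z^3)$ gives
\begin{align*}
e^{-s_0}\Lambda_1(f)&=1+s_1^2+\big(s_2+\tfrac12s_1^2\big)^2+\big(s_3+s_1s_2+\tfrac16s_1^3\big)^2+O(x^4)\\
&=1+x+3x^2+\tfrac{523}{48}x^3+O(x^4).
\end{align*}
The logarithm of the right side is $x+\frac52x^2+\frac{395}{48}x^3+O(x^4)$. Adding $s_0$ yields \eqref{sixth}. Since $\calD(f-e^{i\gamma}z)\ge b^2$ for small $b$ and all $\gamma$, the last statement follows. $\blacksquare$

\section{Monotonicity}

Proposition \ref{curve} also gives a monotonicity formula directly on the disc. It requires only that the logarithm of the exponent be subharmonic.

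\begin{proposition}\label{monotone}
Let $\psi\in C^2(D)$ satisfy $\psi\ge0$, $\Delta\psi\ge0$ and $|\nabla\psi|^2\le\psi\Delta\psi$. Assume that
\[
A(r):=\frac1{4\pi}\int_{|z|<r}\Delta\psi\,dA>0,\qquad0<r<1 .
\]
Then
\[
M(r):=\int_{\Si^1}\exp\Big(\frac{\psi(re^{i\theta})}{A(r)}\Big)d\omega
\]
is nonincreasing on $(0,1)$.
\end{proposition}

\noindent{\bf Proof}:
Fix $r$ and put $\phi=\psi/A(r)$. All integrals below are taken over the circle of radius $r$. We have
\[
\frac12\int r\phi_r\,d\omega=1,\qquad\frac{rA'(r)}{A(r)}=\frac12\int r^2\Delta\phi\,d\omega .
\]
Hence
\[
rM'(r)=\int e^\phi\,r\phi_r\,d\omega-\frac12\int\phi e^\phi d\omega\int r^2\Delta\phi\,d\omega .
\]
Apply Proposition \ref{curve} on $0\le\theta\le2\pi$ with $\rho=e^{\phi/2}$ and $\chi'=\frac12r\phi_r$, so that $\vartheta=1$. Here
\[
|\zeta'|=\tfrac12e^{\phi/2}r|\nabla\phi|\le\tfrac12(\phi e^\phi)^{1/2}(r^2\Delta\phi)^{1/2}.
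\]
By \eqref{iso} and the Cauchy--Schwarz inequality,
\[
\frac12\int e^\phi\,r\phi_r\,d\omega\le\Big(\int|\zeta'|\,d\omega\Big)^2\le\frac14\int\phi e^\phi d\omega\int r^2\Delta\phi\,d\omega .
\]
This says that $M'(r)\le0$. $\blacksquare$

\begin{theorem}\label{minimal}
Let $X:D\to\R^d$ be a nonconstant, weakly conformal harmonic map of finite area $S=\frac12\int_D|\nabla X|^2dA$, vanishing to order $k\ge1$ at $0$. Then
\[
\int_{\Si^1}\exp\Big(\frac{\pi|X|^2}{S}\Big)d\omega\le e^{1/k}.
\]
Equality holds for $X(z)=z^k$.
\end{theorem}

\noindent{\bf Proof}:
Let $\psi=|X|^2$. We have $\Delta\psi=2|\nabla X|^2$, and conformality gives $|\nabla\psi|^2\le2|X|^2|\nabla X|^2=\psi\Delta\psi$. Moreover $\pi A(r)$ is the area of $X$ on $\{|z|<r\}$, so $0<A(r)\le S/\pi$.

Near $0$ we have $X=\re(cz^k)+O(|z|^{k+1})$, where $c\in{\mathbb C}^d\setminus\{0\}$ and, by conformality, $c\cdot c=0$. Thus
\[
\psi=\tfrac12|c|^2r^{2k}(1+O(r)),\qquad A(r)=\tfrac k2|c|^2r^{2k}(1+O(r)),
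\]
and $M(r)\to e^{1/k}$ as $r\to0$. Proposition \ref{monotone} and Fatou's lemma give the inequality. For $X=z^k$ we have $S=k\pi$, so equality holds. $\blacksquare$

\medskip

Holomorphic maps into ${\mathbb C}^n$ are weakly conformal and harmonic. So Theorem \ref{minimal} contains a second proof of Conjecture A, together with its vector-valued version.

\begin{remark}
The same curve inequality gives \eqref{LM}. For harmonic $v$ take $\rho=e^{v/2}$ and $\chi'=1+\frac12rv_r$ on the circle of radius $r$. Then \eqref{iso} and the Cauchy--Schwarz inequality yield
\[
r\frac d{dr}\log\int e^vd\omega\le\frac12\int r^2|\nabla v|^2d\omega ,
\]
and \eqref{LM} follows by integration in $r$.
\end{remark}

\begin{remark}
We leave two questions open.

1) Does $\Lambda_2(f)\le e^2$ hold for every $f\in\calB$ with $\int_{\Si^1}e^{2|f|^2}z\,d\omega=0$? This would be the analogue of the result of \cite{GM}. Theorem \ref{main} proves it for odd $f$, and \eqref{second} is consistent with it.

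2) Does the stability estimate in Proposition \ref{variation} hold with $\nu=6$?
\end{remark}

\begin{thebibliography}{99}

\bibitem{ATU} H. Alexander, B. A. Taylor and J. L. Ullman, Areas of projections of analytic sets, {\em Invent. Math.} 16 (1972), 335--341.

\bibitem{AM} V. V. Andreev and A. Matheson, Extremal functions and the Chang--Marshall inequality, {\em Pacific J. Math.} 162 (1994), 233--246.

\bibitem{Be} R. J. Berman, Analytic torsion, vortices and positive Ricci curvature, arXiv:1006.2988.

\bibitem{CG} S.-Y. A. Chang and C. Gui, A sharp inequality on the exponentiation of functions on the sphere, arXiv:2109.13385.

\bibitem{CM} S.-Y. A. Chang and D. E. Marshall, On a sharp inequality concerning the Dirichlet integral, {\em Amer. J. Math.} 107 (1985), 1015--1033.

\bibitem{CiM} J. Cima and A. Matheson, A nonlinear functional on the Dirichlet space, {\em J. Math. Anal. Appl.} 191 (1995), 380--401.

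\bibitem{Es} M. Ess\'en, Sharp estimates of uniform harmonic majorants in the plane, {\em Ark. Mat.} 25 (1987), 15--28.

\bibitem{GK} M. Ghosh and D. Karmakar, Quantitative stability for the conformally invariant Chang--Gui inequality on the exponentiation of functions on the sphere, arXiv:2508.19930.

\bibitem{GLWY} C. Gui, T. Li, J. Wei and Z. Ye, A positive answer to the generalized Chang--Yang conjecture on $\Si^N$, arXiv:2608.13497.

\bibitem{GM} C. Gui and A. Moradifam, The sphere covering inequality and its applications, {\em Invent. Math.} 214 (2018), 1169--1204.

\bibitem{Ma} D. E. Marshall, A new proof of a sharp inequality concerning the Dirichlet integral, {\em Ark. Mat.} 27 (1989), 131--137.

\bibitem{MP} A. Matheson and A. R. Pruss, Properties of extremal functions for some nonlinear functionals on Dirichlet spaces, {\em Trans. Amer. Math. Soc.} 348 (1996), 2901--2930.

\bibitem{PS} G. P\'olya and G. Szeg\H{o}, {\em Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.

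\bibitem{Sa} M. Sakai, Isoperimetric inequalities for the least harmonic majorant of $|x|^p$, {\em Trans. Amer. Math. Soc.} 299 (1987), 431--472.

\end{thebibliography}

\end{document}
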